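\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}

\title[Invariant manifolds for general multiplicative noise]{Smooth stable and unstable manifolds for stochastic partial differential equations with general multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Invariant manifolds, cocycles, stochastic flows, nonlinear multiplicative noise, generic chaining}

\begin{document}

\begin{abstract}
Duan, Lu and Schmalfu{\ss} constructed smooth stable and unstable manifolds for semilinear stochastic PDEs whose noise is a scalar Brownian multiple of the state. We construct such manifolds for smooth nonlinear Hilbert--Schmidt diffusion coefficients and cylindrical Wiener noise. The main step is to show that the equation generates a smooth random dynamical system. For a quasi-contractive semigroup $e^{At}$, this holds for all such coefficients if and only if $\int_0^1\|e^{At}\|_{HS}^2\,dt<\infty$. The manifolds are local, and an example shows that they need not extend to global graphs.
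\end{abstract}

\maketitle

\section{\bf Introduction}

We study the existence and smoothness of stable and unstable manifolds for the stochastic evolution equation
\begin{equation}\label{spde}
du=(Au+F(u))\,dt+\sigma u\circ db+g(Ru)\,dW
\end{equation}
in a Hilbert space. Here $A$ generates a $C_0$-semigroup $S(t)$, $b$ is a scalar Brownian motion, $W$ is an independent cylindrical Wiener process, $g$ is a nonlinear map with Hilbert--Schmidt values, and $R$ is a bounded linear operator. With $R=I$ this is the standard semilinear equation of Da Prato and Zabczyk \cite{DZ}.

For $g=0$, Duan, Lu and Schmalfu{\ss} \cite{DLS1,DLS2} obtained Lipschitz and smooth stable and unstable manifolds under a spectral gap condition. Their proof begins with a change of variables that removes the stochastic integral. They point out in \cite[Section 2.3]{DLS2} that for a general noise term it is unknown whether the equation generates a random dynamical system at all. The null set in the definition of a solution depends on the initial value, and Kolmogorov's continuity theorem fails for infinite dimensional parameters.

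Our results are as follows; the exact statements are in Sections 4--8. Let $F$ be of class $C^{k,1}$ and $g$ of class $C^{k+1,1}$, and assume the condition (A2) of Section 2, which involves only $S$ and $R$.
\begin{itemize}
\item Equation \eqref{spde} generates a random dynamical system of class $C^{k,1}$.
\item Let $k\ge1$. A stationary solution whose linearization has a tempered dichotomy has local stable and unstable manifolds of class $C^{k,1}$. It also has pseudo-stable and pseudo-unstable manifolds, which are $C^{k,1}$ under a condition on the dichotomy exponents. If $S(t)$ is compact, every gap of the Lyapunov spectrum gives such a dichotomy. Neither $F$ nor $g$ has to be small.
\item For $R=I$ and $\|S(t)\|\le e^{ct}$, condition (A2) is equivalent to $\int_0^1\|S(t)\|_{HS}^2\,dt<\infty$, and it is necessary. For self-adjoint $A$ it says that the resolvent is of trace class.
\end{itemize}
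If $R$ is Hilbert--Schmidt, (A2) holds for every $C_0$-semigroup, so the equations of \cite{DLS2} with smooth $F$ are included. The conclusion of \cite{DLS2} for $g=0$ is global, while ours is local. Example \ref{ex} shows that the global statement is false already for arbitrarily small nonlinear noise in the plane. We do not treat merely Lipschitz $g$, and for general pairs $(S,R)$ we do not know whether all of (A2) is necessary.

Our approach replaces Kolmogorov's theorem by generic chaining \cite{Tal}, with nets made of adapted processes. Adapted nets are familiar in online learning \cite{RST,BDR}, and chaining was applied to finite dimensional flows in \cite{Sch}. The new point is a splitting of the stochastic convolution. One part lies in a fixed deterministic compact set, and the other is small and is again approximated by adapted nets. A single sequence of nets then controls all Picard iterates from all initial values. Once the cocycle is available, we use the Lyapunov--Perron method as in \cite{DLS2}, with a tempered cut-off as in \cite{CDLS}.

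The closest earlier work is that of Mohammed, Zhang and Zhao \cite{MZZ}. Building on Ruelle \cite{Rue}, they obtained smooth cocycles and local invariant manifolds for infinite dimensional noise with a \emph{linear} diffusion coefficient. Linear noise is also treated in \cite{CDLS}, and linear flows in \cite{Fla,GP}. For nonlinear coefficients, invariant manifolds are known for fractional noise with Hurst index above $1/2$ \cite{GLS}, for finite dimensional rough noise \cite{KN,MG,GVR2}, and in a mean-square rather than pathwise sense \cite{LZH}. Cocycles for infinite dimensional rough noise with smoothing coefficients are constructed in \cite{HN}. Using regularity structures, Esquivel and Weber \cite{EW} recently constructed a flow for the Allen--Cahn equation with multiplicative white noise, and Ghani Varzaneh \cite{GV} constructed invariant manifolds for a class of singular equations. These two papers concern pointwise coefficients and singular noise; they neither contain our results nor follow from them.

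Section 2 fixes the assumptions and collects some tools. Section 3 contains the chaining estimate, and Section 4 the construction of the cocycle. Stable manifolds are constructed in Section 5 and shown to be smooth in Section 6. Section 7 treats unstable manifolds, and Section 8 the optimality of the results.

\section{\bf Stochastic PDEs and Random Dynamical Systems}

\subsection{Stochastic PDEs with a General Multiplicative Noise}
Let $H,U,E$ be real separable Hilbert spaces, and let $H_c$ be a countable dense $\mathbb Q$-linear subspace of $H$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $L_2(U,H)$ for the space of Hilbert--Schmidt operators. The semigroup $S$ acts on $H$, and $M_0=\sup_{t\le1}\|S(t)\|$. Further, $R\in L(H,E)$, $\sigma\in\R$, and $W$ is cylindrical on $U$. The $db$ integral in \eqref{spde} is of Stratonovich type and the $dW$ integral is of It\^o type.

A map is \emph{of class $C^{k,1}$} if it is $C^k$ and if it and its derivatives up to order $k$ are Lipschitz on its whole domain. We make two assumptions.

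\smallskip\noindent
{\bf (A1)} For some integer $k\ge0$, $F:H\to H$ is of class $C^{k,1}$ and $g:E\to L_2(U,H)$ is of class $C^{k+1,1}$.

\smallskip\noindent
{\bf (A2)} $\int_0^1\|RS(t)\|_2^2\,dt<\infty$, and $w(T):=\E\sup_{t\le T}|Z(t)|\to0$ as $T\to0$, where
\[
Z(t)=\int_0^tS(t-s)^*R^*\,d\widetilde W(s).
\]
Here $\widetilde W$ is a cylindrical Wiener process on $E$, and the supremum runs over dyadic multiples of $T$.

\smallskip
Solutions are always continuous adapted mild solutions. Under (A1) they exist, are unique, and are continuous in probability with respect to the initial time and value \cite[Chapters 7, 9]{DZ}.

Let $\cK\subset L^2(0,T;E)$ be the closed convex hull of the functions
\[
t\mapsto 1_{\{t\ge s\}}RS(t-s)y,\qquad 0\le s\le T,\quad |y|\le1 .
\]
The integral of such a function against $\widetilde W$ is $\langle y,\int_s^TS(t-s)^*R^*d\widetilde W(t)\rangle$. Reversing time, we see that $w(T)$ is the Gaussian width of $\cK$:
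\begin{equation}\label{width}
w(T)=\E\sup_{p\in\cK}\int_0^T\langle p,d\widetilde W\rangle .
\end{equation}

\begin{lemma}\label{A2}
Condition {\rm(A2)} holds in each of the following cases.
\begin{itemize}
\item[(i)] $\int_0^1t^{-\varepsilon}\|RS(t)\|_2^2\,dt<\infty$ for some $\varepsilon>0$.
\item[(ii)] $R=I$, $\|S(t)\|\le e^{ct}$ for some $c\ge0$, and $\int_0^1\|S(t)\|_2^2\,dt<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), $Z$ has continuous paths by the factorization method \cite[Theorem 5.9]{DZ}. Fernique's theorem and dominated convergence give $w(T)\to0$.

In case (ii), replacing $S(t)$ by $e^{-ct}S(t)$ reduces \eqref{width} by at most a factor $e^c$, by the Sudakov--Fernique inequality. So we may assume $c=0$. Let $\tau_l=2^{-l}T$, and let $m_l$ be the maximum of $|S(\tau_l)^*Z(t)|$ over $t\in\tau_l\mathbb Z\cap[0,T]$. For $t\in\tau_{l+1}\mathbb Z\cap(0,T]$, let $t'$ be the last point of $\tau_l\mathbb Z$ strictly before $t$. Then $S(\tau_{l+1})^*Z(t)=a_t+\zeta_t$, where
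\[
a_t=S(\tau_{l+1}+t-t')^*Z(t'),\qquad \zeta_t=\int_{t'}^tS(\tau_{l+1}+t-s)^*d\widetilde W(s).
\]
We have $|a_t|\le m_l$. The Gaussian vector $\zeta_t$ is independent of $a_t$, its covariance has norm at most $\tau_l$, and
\[
\E|\zeta_t|^2\le e_l:=\int_{\tau_{l+1}}^{3\tau_{l+1}}\|S(s)\|_2^2\,ds .
\]
Put $X_l=\max_t|\langle a_t/|a_t|,\zeta_t\rangle|$ and $Y_l=\max_t|\zeta_t|$. Gaussian concentration gives $\E X_l^2\le C(l+1)\tau_l$ and $\E Y_l^2\le2e_l+C(l+1)\tau_l$. Since $m_{l+1}^2\le(m_l+X_l)^2+Y_l^2$, induction yields
\[
m_l\le\sum_jX_j+\Big(m_0^2+\sum_jY_j^2\Big)^{1/2}.
\]
Letting $l\to\infty$, we get $w(T)^2\le CT+C\int_0^{2T}\|S(s)\|_2^2\,ds$.
\end{proof}

The diagonal case of (ii) is covered by \cite{IMMTZ}. Case (i) includes every Hilbert--Schmidt $R$. It also includes the Dirichlet Laplacian on a bounded domain of $\R^d$ with $R=(-\Delta)^{-a}$, where $a\ge0$ and $a>(d-2)/4$.

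\subsection{Random Dynamical Systems}
Let $\Omega=C_0(\R,\R^{\mathbb N})$ carry its Borel $\sigma$-algebra and the Wiener measure $\mathbb P$. The coordinates are $b$ and the components of $W$. The shift is $\theta_t\omega=\omega(t+\cdot)-\omega(t)$, and $\theta_1$ is ergodic. Let $\cF_t$ be the completed $\sigma$-algebra generated by the increments before time $t$.

We say that \eqref{spde} \emph{generates a continuous random dynamical system} if, on a $\theta$-invariant set of full measure, there is a measurable map $\phi(t,\omega,x)$, continuous in $(t,x)\in[0,\infty)\times H$, such that
\[
\phi(0,\omega,\cdot)={\rm id},\qquad\phi(t+s,\omega,x)=\phi(t,\theta_s\omega,\phi(s,\omega,x)),
\]
and such that $\phi(\cdot,\cdot,x)$ is a version of the solution starting at $x$, for each $x$. A \emph{stationary solution} is an $\cF_0$-measurable random variable $u^*$ with $\phi(t,\omega,u^*(\omega))=u^*(\theta_t\omega)$ for all $t\ge0$, on an invariant set of full measure. If $F(0)=0$ and $g(0)=0$, one example is $u^*=0$.

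A random variable $K>0$ is \emph{tempered} if $n^{-1}\log K(\theta_n\omega)\to0$ almost surely as $n\to\pm\infty$. The following criterion is standard.

\begin{lemma}\label{temp}
If $(\log K-\log K\circ\theta_1)^+$ is integrable, then $K$ is tempered.
\end{lemma}

\begin{proof}
The forward and backward ergodic averages of $\log K-\log K\circ\theta_1$ converge almost surely in $[-\infty,\infty)$. They telescope, so they tend to $0$ in probability.
\end{proof}

\subsection{Differences and Smoothness}
Let $f$ map an open convex subset of a Banach space into a Banach space, and put $\Delta_yf(x)=f(x+y)-f(x)$. Given $y_1,\dots,y_m$ and $B\subset\{1,\dots,m\}$, write $\Delta_B=\prod_{i\in B}\Delta_{y_i}$ and $y_B=\sum_{i\in B}y_i$. Let $[f]_m$ be the least constant such that
\[
|\Delta_{y_1}\cdots\Delta_{y_m}f(x)|\le[f]_m|y_1|\cdots|y_m|
\]
whenever all the points $x+y_B$ lie in the domain. We recall two elementary facts.

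\begin{lemma}\label{diff}
{\rm(i)} The map $f$ is of class $C^{k,1}$ if and only if $[f]_1,\dots,[f]_{k+1}$ are finite. In that case $[f]_m$ is the Lipschitz constant of $D^{m-1}f$.

{\rm(ii)} If $f$ is of class $C^{m-1,1}$ and $v$ takes values in its domain, then
\[
|\Delta_{y_1}\cdots\Delta_{y_m}(f\circ v)(x)|\le\sum_\pi[f]_{|\pi|}\prod_{B\in\pi}\ \max_{B'\cap B=\emptyset}|\Delta_Bv(x+y_{B'})| ,
\]
where $\pi$ runs over the partitions of $\{1,\dots,m\}$.
\end{lemma}

\begin{proof}
(i) The mean value theorem bounds $[f]_m$ by the Lipschitz constant of $D^{m-1}f$. Conversely, let $k\ge1$. Then $|\Delta_yf(x)-2\Delta_{y/2}f(x)|\le[f]_2|y|^2/4$. Hence $2^n\Delta_{y/2^n}f(x)$ has a limit $\ell(y)$, and $|\Delta_yf(x)-\ell(y)|\le[f]_2|y|^2$. The limit is bounded by $[f]_1|y|$, and it is additive because $\Delta_{y+y'}=\Delta_y+\Delta_{y'}+\Delta_y\Delta_{y'}$. So $Df(x)=\ell$ and $[Df]_m\le[f]_{m+1}$. Now use induction on $k$.

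(ii) Write $\Delta_{y_1}(f\circ v)=\int_0^1Df(v+\tau\Delta_{y_1}v)\Delta_{y_1}v\,d\tau$. Apply the Leibniz rule for the remaining differences, and the induction hypothesis to $Df$.
\end{proof}

\section{\bf An Estimate Uniform in the Initial Value}

In this section $T\le1$, and $L^2$ norms are taken over $[0,T]$ for fixed $\omega$. We put
\[
\kappa(T)=w(T)+T^{1/4},\qquad(S\diamond h)(t)=\int_0^tS(t-s)h(s)\,dW(s).
\]
We use two known results. The first is the maximal inequality \cite[Proposition 7.3]{DZ}, rescaled in time: for $\tau\le1$,
\begin{equation}\label{max}
\E\sup_{t\le\tau}|(S\diamond h)(t)|^4\le C(M_0)\,\tau\,\E\int_0^\tau\|h\|_2^4\,ds .
\end{equation}
The second is Talagrand's majorizing measure theorem \cite[Theorem 2.10.1]{Tal}. Applied to $3\cK$, it gives by \eqref{width} sets $\mathcal N_n\subset L^2(0,T;E)$ with at most $2^{2^n}$ elements such that
\begin{equation}\label{mm}
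\sum_{n\ge0}2^{n/2}\dist(p,\mathcal N_n)\le Cw(T)\qquad\text{for all }p\in3\cK .
\end{equation}

We first consider a single integrand. Let $n\ge1$, $q=2^n$ and $t_j=jT/q$. Define
\[
\zeta_j=\int_{t_{j-1}}^{t_j}S(t_j-s)h\,dW,\qquad Q_nh(t)=\int_{t_j}^tS(t-s)h\,dW\quad(t_j\le t<t_{j+1}).
\]
Then
\begin{equation}\label{split}
(S\diamond h)(t)=\sum_{0<t_j\le t}S(t-t_j)\zeta_j+Q_nh(t).
\end{equation}

\begin{lemma}\label{one}
Let $h$ be progressively measurable with $\|h\|_2\le L$, and put $\mu_n(h)=\|h\|_{L^2}+L\sqrt T\,2^{-n}$. There is $C=C(M_0)$ such that, outside an event of probability at most $C2^{-8q}$,
\[
\sum_j|\zeta_j|+\sup_t|(S\diamond h)(t)|\le C2^{n/2}\mu_n(h),\qquad\|Q_nh\|_{L^2}\le C\sqrt T\,\mu_n(h).
\]
\end{lemma}

\begin{proof}
Let $X$ be a continuous $H$-valued martingale starting from $0$, with scalar quadratic variation $\langle X\rangle$. The Hessian of $\cosh(\lambda|\cdot|)$ is at most $\lambda^2\cosh(\lambda|\cdot|)I$. So $\cosh(\lambda|X|)e^{-\lambda^2\langle X\rangle/2}$ is a supermartingale, as in Pinelis \cite{Pin}. Therefore $\exp(\lambda|X|-\lambda^2\langle X\rangle/2)$ has conditional expectation at most $2$, given the past at the starting time.

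Put $V=M_0^2\|h\|_{L^2}^2$. For $0\le r\le1$ let
\[
Y_r=\sum_{j=0}^{q-1}\Big|\int_{t_j}^{t_j+rT/q}S(t_j+rT/q-s)h\,dW\Big| .
\]
Successive conditioning gives $\E\exp(\lambda Y_r-\lambda^2V/2)\le2^q$. Note that $Y_1=\sum_j|\zeta_j|$ and that
\[
\|Q_nh\|_{L^2}\le\sqrt{T/q}\;\bar Y,\qquad\text{where }\bar Y^2=\int_0^1Y_r^2\,dr .
\]
Since $y\mapsto\cosh(\lambda\sqrt y)$ is convex, $e^{\lambda\bar Y}\le2\int_0^1e^{\lambda Y_r}dr$. Finally, let $N=2^{16q}$ and $Y^*=\max_{1\le j\le N}|(S\diamond h)(jT/N)|$. Each of $Y=Y_1,\bar Y,Y^*$ then satisfies $\E\exp(\lambda Y-\lambda^2V/2)\le2N$. Hence
\[
\mathbb P\big(Y>\lambda V/2+20q/\lambda\big)\le2^{1-12q}.
\]
Use this for $\lambda=\sqrt q/\varepsilon_i$, where $\varepsilon_i=L\sqrt T2^{-i}$ and $0\le i\le n$. For given $\omega$, the least $\varepsilon_i\ge\|h\|_{L^2}$ is at most $2\mu_n(h)$. So all three variables are at most $C\sqrt q\,\mu_n(h)$, outside an event of probability $C2^{-8q}$.

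It remains to bound $S\diamond h$ between the points $jT/N$. We have $\sup_t|S\diamond h|\le M_0Y^*+Y'$, where $Y'$ is the largest supremum of the convolutions restarted on the $N$ subintervals. By \eqref{max},
\[
\mathbb P\big(Y'>L\sqrt T\,N^{-1/8}\big)\le CN^{-1/2}=C2^{-8q}.
\]
Since $N^{-1/8}\le2^{-n}$, the lemma follows.
\end{proof}

\begin{theorem}\label{chain}
Assume {\rm(A2)} and let $L\ge1$. There are $T_0,C>0$, depending only on $L,S,R$, such that the following holds for $T\le T_0$.

Let $G(t,\omega,v)\in L_2(U,H)$ be progressively measurable. Suppose that it vanishes at $v=0$ and is $L$-Lipschitz in $v$ for $|v|\le(M_0+1)\|R\|$. For $i\in\mathbb N$, let $s_i\in[0,T]$, let $x_i$ be $\cF_{s_i}$-measurable with $|x_i|\le1$, and let $u_i$ be a continuous adapted process on $[s_i,T]$ with
\[
u_i(t)=S(t-s_i)x_i+\int_{s_i}^tS(t-s)f_i(s)\,ds+\int_{s_i}^tS(t-s)G(s,Ru_i(s))\,dW .
\]
Here $f_i$ is progressively measurable, and $|f_i(t)|\le L$ whenever $|u_i(t)|\le M_0+1$. Then, with probability at least $1-e^{-1/\sqrt T}$,
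\begin{equation}\label{unif}
\sup_i\ \sup_{s_i\le t\le T}|u_i(t)-S(t-s_i)x_i|\le C\kappa(T)\le\tfrac12 .
\end{equation}
\end{theorem}

\begin{proof}
Compose $G$ with the radial retraction onto the ball of radius $(M_0+1)\|R\|$, and replace $f_i$ by $0$ where $|u_i|>M_0+1$. The solutions of the new equations agree with the $u_i$ until their norm reaches $M_0+1$, and \eqref{unif} for the new solutions prevents this. After enlarging $L$, we may thus assume that $G$ is globally $L$-Lipschitz, $\|G\|_2\le L/2$ and $|f_i|\le L$.

Extend $u_i$ and $f_i$ by $0$ before $s_i$. Define Picard iterates by $u_i^0=0$ and
\[
u_i^{m+1}(t)=1_{\{t\ge s_i\}}S(t-s_i)x_i+\int_0^tS(t-s)f_i\,ds+\big(S\diamond G(Ru_i^m)\big)(t).
\]
By \eqref{max}, they converge to $u_i$ uniformly in $t$, in probability. So it suffices to prove \eqref{unif} for all iterates with $m\ge1$, on one event. Enumerate the processes $Ru_i^m$ as $v_1,v_2,\dots$.

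\smallskip\noindent\emph{Step 1: the nets.}
Choose $n_0$ with $T^{-1/2}\le2^{n_0}<2T^{-1/2}$. We define finite sets $\cA_n$ of progressively measurable $E$-valued processes. Let $\cA_{n_0}=\cA_{n_0+1}=\{0\}$. For $n\ge n_0$, let $\cA_{n+2}$ consist of $v_1,\dots,v_n$ and of all processes
\[
\nu+\sum_{l=n_0+1}^nRQ_l\big(G(a_l)-G(a_{l-1})\big),\qquad\nu\in\mathcal N_n,\quad a_l\in\cA_l .
\]
By induction $|\cA_n|\le2^{2^n}$, because $2^{2^n}\prod_{l\le n}2^{2^l}+n\le2^{2^{n+2}}$.

For each $n>n_0$, apply Lemma \ref{one} to all $h=G(a)-G(a')$ with $a\in\cA_n$ and $a'\in\cA_{n-1}$. The total exceptional probability is at most
\[
C\sum_{n>n_0}2^{2\cdot2^n}2^{-8\cdot2^n}\le e^{-1/\sqrt T}
\]
for small $T$. Fix $\omega$ outside this event. We also discard the null set on which \eqref{split} or linearity of the integral fails for one of these countably many integrands. The rest of the proof is deterministic.

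\smallskip\noindent\emph{Step 2: the induction.}
Put
\[
\Gamma(v)=\sum_{n\ge n_0}2^{n/2}\dist_{L^2}(v,\cA_n),\qquad\kappa=\kappa(T).
\]
We show by induction on $m$ that $\Gamma(Ru_i^m)\le C_1\kappa$, for a constant $C_1$ fixed below. This is clear for $m=0$.

Assume it for $v=Ru_i^m$. Let $a_n\in\cA_n$ be nearest to $v$ at our $\omega$, with $a_n=v$ for all large $n$. Put $h_n=G(a_n)-G(a_{n-1})$. Since $G(a_{n_0})=0$, we have the finite sum $G(v)=\sum_{n>n_0}h_n$. The Lipschitz bound gives
\[
\Sigma:=\sum_{n>n_0}2^{n/2}\mu_n(h_n)\le C(\Gamma(v)+\sqrt T)\le C(C_1+1)\kappa .
\]
By Lemma \ref{one}, $\sup_t|S\diamond G(v)|\le C\Sigma$. For small $T$ this proves \eqref{unif} for $u_i^{m+1}$. In particular $|u_i^{m+1}|\le M_0+1$.

Now split each $S\diamond h_n$ by \eqref{split}, at level $n$. We obtain
\[
Ru_i^{m+1}=p+\sum_{n>n_0}RQ_nh_n ,
\]
where $p$ collects the initial value, the drift and all terms $1_{\{t\ge t_j\}}RS(t-t_j)\zeta_j$. By the definition of $\cK$ and Lemma \ref{one},
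\[
p\in(1+LT+C\Sigma)\cK\subset3\cK
\]
for small $T$. By the definition of $\cA_{n+2}$ and the last bound of Lemma \ref{one},
\[
\dist(Ru_i^{m+1},\cA_{n+2})\le\dist(p,\mathcal N_n)+C\sqrt T\sum_{l>n}\mu_l(h_l),\qquad n\ge n_0 .
\]
Multiply by $2^{(n+2)/2}$, sum over $n$, and use \eqref{mm}. The levels $n_0$ and $n_0+1$ contribute at most $C2^{n_0/2}\sqrt T\le CT^{1/4}$ to $\Gamma$. Thus
\[
\Gamma(Ru_i^{m+1})\le C_2(\kappa+\sqrt T\,\Sigma),
\]
with $C_2$ independent of $C_1$. Take $C_1=2C_2$. Then take $T_0$ so small that the smallness conditions above hold and $\sqrt T\,\Sigma\le\kappa$. This closes the induction.
\end{proof}

\section{\bf Smooth Cocycles}

\begin{theorem}\label{rds}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{itemize}
\item[(i)] Equation \eqref{spde} generates a continuous random dynamical system $\phi$. For every $\omega$ in its domain, $\phi(t,\theta_s\omega,x)$ is continuous in $(s,t,x)$, and $\phi(t,\omega,\cdot)$ is of class $C^{k,1}$ on every ball.
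\item[(ii)] For every stationary solution $u^*$ there is $\Lambda\ge1$ with $\E\log\Lambda<\infty$ such that, on the ball $|x-u^*(\omega)|<1/\Lambda(\omega)$,
\[
[\phi(t,\omega,\cdot)]_m\le\Lambda(\omega)\qquad(0\le t\le1,\ 1\le m\le k+1).
\]
\item[(iii)] If $k\ge1$ and $S(t)$ is compact for $t>0$, then $D\phi(1,\omega,u^*(\omega))$ is almost surely compact.
\end{itemize}
\end{theorem}

We first treat one short time step. Put $S_b(t,s)=e^{\sigma(b(t)-b(s))}S(t-s)$.

\begin{lemma}\label{step}
Let $\bar u$ be a solution on a compact interval $J$ of length $T$, and let $\rho\ge1$. Each of the following holds outside an event of probability at most $Ce^{-1/\sqrt T}$. The constants do not depend on $\bar u$ or $J$, and only $T_\rho$ and $C_\rho$ depend on $\rho$.

{\rm(a)} Let $T\le T_0$, and let $u_i$ be countably many solutions starting at times $s_i\in J$. Then $\|S_b(t,s)\|\le e^2M_0$ for $s\le t$ in $J$. Every $u_i$ with $|u_i(s_i)-\bar u(s_i)|\le\rho$ satisfies, for $t\ge s_i$ in $J$,
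\[
\big|u_i(t)-\bar u(t)-S_b(t,s_i)\big(u_i(s_i)-\bar u(s_i)\big)\big|\le C\rho\,\kappa(T).
\]

{\rm(b)} Let $T\le T_\rho$. For $s\le t$ in $J$ with $s$ rational, there are maps $\psi_{s,t}$ on the ball $|x-\bar u(s)|<\rho$, continuous in $t$, such that
\[
[\psi_{s,t}]_m\le C_\rho\quad(m\le k+1),\qquad[\psi_{s,t}-S_b(t,s)]_1\le C_\rho\kappa(T).
\]
For each $\cF_s$-measurable $x$, the path $\psi_{s,\cdot}(x)$ agrees almost surely, wherever it is defined, with the solution starting from $x$ at time $s$.
\end{lemma}

\begin{proof}
Let $z(t)=\sigma(b(t)-b(\min J))$, stopped when $|z|=1$. The probability that it is stopped in $J$ is at most $Ce^{-1/\sqrt T}$, and we discard this event. Following \cite{DLS2}, write $u=\bar u+3\rho e^zv$. By It\^o's formula, until $z$ is stopped,
\begin{equation}\label{norm}
dv=(Av+\tilde F(t,v))\,dt+G(t,Rv)\,dW,
\end{equation}
where
\[
\tilde F(t,v)=\frac{F(\bar u+3\rho e^zv)-F(\bar u)}{3\rho e^z},\qquad G(t,y)=\frac{g(R\bar u+3\rho e^zy)-g(R\bar u)}{3\rho e^z}.
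\]
These coefficients vanish at $0$ and have the same Lipschitz constants as $F$ and $g$. Their higher seminorms in (A1) are bounded in terms of $\rho$. Also, $|u-\bar u|\le\rho$ implies $|v|<1$. Thus (a) is Theorem \ref{chain} for \eqref{norm}, with initial values outside the unit ball replaced by $0$.

For (b), let $v(x)$ solve \eqref{norm} from $x$ at a rational time $s$. Fix $m\le k+1$. Take $x\in H_c$ and nonzero $y_1,\dots,y_m\in H_c$ such that all $x+y_B$ lie in the open unit ball. Let $V$ be the process in $H^{3^m}$ with components
\[
\Delta_Bv(x+y_{B'})\Big/\prod_{i\in B}|y_i|,\qquad B\cap B'=\emptyset .
\]
Each component has initial norm at most $1$. For a $C^1$ map $f$, define
\[
\mathcal Df(a,a',c)=\Big(f(a),\ f(a'),\ \int_0^1Df(a+\tau(a'-a))c\,d\tau\Big).
\]
If $v$ and $v'$ have noise terms $f(Rv)$ and $f(Rv')$, then the triple $(v,v',(v'-v)/\lambda)$ has noise coefficient $\mathcal Df$, for every $\lambda>0$. By induction, $V$ solves an equation with the diagonal operators $S,R$ and with noise coefficient $\mathcal D^mG$.

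This coefficient does not depend on $s,x,y_1,\dots,y_m$. It vanishes at $0$, and it is Lipschitz on bounded sets, uniformly in $(t,\omega)$, because $g$ is of class $C^{m,1}$. By Lemma \ref{diff}(ii), the drift of $V$ is bounded where $V$ is bounded, because $F$ is of class $C^{m-1,1}$. The diagonal operators satisfy (A2), with $w$ multiplied by at most $3^m$.

So Theorem \ref{chain} applies to the countable family of all processes $3^{-m/2}V$. It gives $[v(t,\cdot)]_m\le3^{m/2}(M_0+1)$ and, for $m=1$, $[v(t,\cdot)-S(t-s)]_1\le C_\rho\kappa(T)$, for arguments in $H_c$. Extend $v$ to the unit ball by continuity and return to the variable $u$. The last assertion follows by approximating the initial value of \eqref{norm} by $H_c$-valued random variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rds}]
\emph{Step 1: a two-parameter flow.}
Fix $N\in\mathbb N$ and a solution $\bar u$ on $[-N,N]$. Divide this interval into steps of length $1/n$. Consider all solutions starting from points of $H_c$ at rational times.

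By Lemma \ref{step}(a), one step increases a bound $\rho$ on the distance from $\bar u$ by at most a fixed factor $C_0$. Apply this on the $j$-th step with radius $\rho C_0^{j-1}$. The exceptional probability is $O(ne^{-\sqrt n})$, and $n$ is arbitrary. So almost surely, for each $\rho$, the solutions that start within distance $\rho$ of $\bar u$ stay in a common bounded set.

By the Borel--Cantelli lemma, almost surely, for each integer radius, (a) and (b) hold on all steps once $n$ is large. Take a radius larger than the bound just found and compose the maps from (b). By Lemma \ref{diff}(ii), we obtain maps $\psi_{s,t}:H\to H$ for rational $s$. They are continuous in $t$, are of class $C^{k,1}$ on each ball uniformly in $s,t$, and represent the solutions. By uniqueness and continuity in $x$,
\[
\psi_{s,t}=\psi_{s',t}\circ\psi_{s,s'}\qquad\text{for rational }s\le s'\le t .
\]

For $x\in H_c$, the set $\{x-\bar u(s):|s|\le N\}$ is compact. Hence (a) shows that $\psi_{s,t}(x)-x\to0$ as $n\to\infty$, uniformly over $s\le t$ in the same step. Set $\psi_{s,t}={\rm id}$ for $t\le s$. The flow identity and the local Lipschitz bound now show that $s\mapsto\psi_{s,t}(x)$ is uniformly continuous, uniformly in $t$. So $\psi$ extends to all real $s$. The extension is jointly continuous, satisfies the same bounds and the flow identity, and represents the solutions.

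Let $N\to\infty$. Choose a Borel version of $\psi$, and put $\psi={\rm id}$ on the exceptional null set.

\smallskip\noindent\emph{Step 2: perfection.}
We use a standard argument, as in \cite[Appendix B]{Zim}. Put $\psi^r_{s,t}(\omega)=\psi_{s-r,t-r}(\theta_r\omega)$. By uniqueness, $\psi^r=\psi$ almost surely for each $r$. Let $\Omega_1$ be the set of $\omega$ for which $r\mapsto\psi^r(\omega)$ is constant almost everywhere, and let $\hat\psi(\omega)$ be that constant. Equality of two flows can be tested on countably many $(s,t,x)$. So by Fubini's theorem $\Omega_1$ is measurable and of full measure, $\hat\psi$ is measurable, and $\hat\psi=\psi$ almost surely. Since
\[
\psi^r_{s,t}(\theta_\tau\omega)=\psi^{r+\tau}_{s+\tau,t+\tau}(\omega),
\]
the set $\Omega_1$ is invariant and $\hat\psi_{s,t}(\theta_\tau\omega)=\hat\psi_{s+\tau,t+\tau}(\omega)$. Thus $\phi(t,\omega,\cdot)=\hat\psi_{0,t}(\omega)$ has all the properties in (i).

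\smallskip\noindent\emph{Step 3: bounds near $u^*$.}
Take $\bar u(t)=u^*(\theta_t\omega)$ and $\rho=1$ in Lemma \ref{step}(b), and denote the resulting constant $C_\rho$ by $C_*\ge1$. Let $n(\omega)$ be the least admissible $n$ for which (b) holds on all $n$ steps of $[0,1]$. Then $\mathbb P(n(\omega)>n)\le Cne^{-\sqrt n}$ for large $n$, so $n(\omega)$ is integrable.

Orbits that start within distance $C_*^{-n(\omega)}$ of $u^*$ stay within distance $1$ of $\bar u$. Let $P$ be the number of partitions of $k+1$ points. By Lemma \ref{diff}(ii) and induction on $j$, a composition of $j$ steps has $[\,\cdot\,]_m\le(PC_*)^{mj}$ on this ball. This proves (ii) with $\Lambda=(PC_*)^{(k+1)n(\omega)}$.

Finally, $D\phi(1,\omega,u^*)=D\psi_{1-1/n,1}\,D\psi_{0,1-1/n}$, with derivatives taken along $\bar u$. The second factor has norm at most $\Lambda$. For large $n$, the first is within $C_*\kappa(1/n)$ of the compact operator $S_b(1,1-1/n)$. This proves (iii).
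\end{proof}

\section{\bf Lipschitz Stable Manifolds}

In Sections 5--7 we assume (A1) with $k\ge1$ and (A2), and we fix a stationary solution $u^*$. Statements hold for almost every $\omega$. We move $u^*$ to the origin by setting
\[
\varphi(t,\omega,x)=\phi(t,\omega,u^*(\omega)+x)-u^*(\theta_t\omega),\qquad\Phi(n,\omega)=D\varphi(n,\omega,0).
\]

\begin{definition}
The cocycle $\Phi$ has a \emph{tempered dichotomy} with exponents $\alpha>\beta$ if there are strongly measurable complementary projections $P^\pm(\omega)$, with ranges $H^\pm(\omega)$, and a tempered $K\ge1$ such that:
\begin{itemize}
\item[(i)] $\Phi(1,\omega)P^\pm(\omega)=P^\pm(\theta_1\omega)\Phi(1,\omega)$;
\item[(ii)] $\Phi(1,\omega)$ maps $H^+(\omega)$ isomorphically onto $H^+(\theta_1\omega)$, which defines $\Phi(n,\omega)P^+(\omega)$ for $n<0$;
\item[(iii)] $\|\Phi(n,\omega)P^-(\omega)\|\le K(\omega)e^{\beta n}$ for $n\ge0$, and $\|\Phi(n,\omega)P^+(\omega)\|\le K(\omega)e^{\alpha n}$ for $n\le0$.
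\end{itemize}
\end{definition}

\begin{lemma}\label{dich}
{\rm(i)} Let $S(t)$ be compact for $t>0$. The Lyapunov exponents of $\Phi$ have no finite accumulation point. For every other real $\eta$, there is a tempered dichotomy with $\beta<\eta<\alpha$.

{\rm(ii)} Let $u^*=0$ and $Dg(0)=0$. Suppose that $A+DF(0)$ has an exponential dichotomy with exponents $\alpha'>\beta'$. Then $\Phi$ has a tempered dichotomy, with the same projections, whenever $\beta'<\beta<\alpha<\alpha'$.
\end{lemma}

\begin{proof}
(i) By Theorem \ref{rds}, $\Phi(1,\cdot)$ is compact and strongly measurable, and $\log^+\|\Phi(1,\cdot)\|$ is integrable. The semi-invertible multiplicative ergodic theorem \cite{GTQ,GVR1} gives the claim about the exponents. It also gives numbers $\beta<\eta<\alpha$ and projections of tempered norm that satisfy (i) and (ii) of the definition, such that
\[
\sup_{n\ge0}e^{-\beta n}|\Phi(n,\omega)x|<\infty\ \text{ on }H^-,\qquad\sup_{n\le0}e^{-\alpha n}|\Phi(n,\omega)x|<\infty\ \text{ on }H^+ .
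\]
By the uniform boundedness principle, the corresponding suprema $K^-$ and $K^+$ of operator norms are finite. If $H^\pm\neq\{0\}$, the cocycle property gives
\[
K^\pm(\omega)\le\max\{1,C\|\Phi(1,\omega)\|\}\,K^\pm(\theta_1\omega).
\]
So they are tempered by Lemma \ref{temp}. Take $K=K^-\|P^-\|+K^+\|P^+\|$.

(ii) Here $\Phi(n,\omega)=e^{\sigma b(n)}e^{(A+DF(0))n}$. For $\varepsilon>0$, the variable $\sup_{n\in\mathbb Z}e^{\sigma b(n)-\varepsilon|n|}$ is finite, and it is tempered by Lemma \ref{temp}.
\end{proof}

Case (ii) is the setting of \cite{DLS2} with an added nonlinear noise; there $H^+$ may be infinite dimensional. As in \cite{DLS2}, we define the stable set by a growth rate:
\[
\cW^s(\omega)=\Big\{x:\ \limsup_{t\to\infty}t^{-1}\log|\varphi(t,\omega,x)|<\eta\Big\}.
\]
Clearly $\varphi(t,\omega,\cW^s(\omega))\subset\cW^s(\theta_t\omega)$ for all $t\ge0$.

\begin{theorem}\label{stable}
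Suppose that $\Phi$ has a tempered dichotomy, and let $\beta<\eta<\alpha$. There are a tempered $\rho>0$ and Lipschitz maps $h^s(\cdot,\omega):H^-(\omega)\to H^+(\omega)$, measurable in $\omega$, with $h^s(\xi,\omega)=o(|\xi|)$ at $0$, whose graphs
\[
M^s(\omega)=\{\xi+h^s(\xi,\omega):\xi\in H^-(\omega)\}
\]
are locally invariant: if $x\in M^s(\omega)$ and $|x|\le\rho(\omega)$, then $\varphi(1,\omega,x)\in M^s(\theta_1\omega)$.

If $\eta<0$, there is a tempered $\delta>0$ with the following properties. Let $M^s_{\rm loc}(\omega)$ be the part of $M^s(\omega)$ over $|\xi|<\delta(\omega)$. Then $\varphi(n,\omega,M^s_{\rm loc}(\omega))\subset M^s_{\rm loc}(\theta_n\omega)$ for all large $n$, and
\begin{equation}\label{Ws}
\cW^s(\omega)=\bigcup_{n\ge0}\varphi(n,\omega,\cdot)^{-1}M^s_{\rm loc}(\theta_n\omega).
\end{equation}
\end{theorem}

\begin{proof}
Fix a compact interval $\mathcal I\subset(\beta,\alpha)$ with $\eta$ in its interior. Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. For a small $c\in(0,1/2)$, put
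\[
\rho(\omega)=\frac{c}{\Lambda(\omega)K(\theta_1\omega)},\qquad r(\omega,x)=\chi\big(|x|^2/\rho(\omega)^2\big)\big(\varphi(1,\omega,x)-\Phi(1,\omega)x\big).
\]
By Theorem \ref{rds}(ii), $D\varphi(1,\omega,\cdot)$ is $\Lambda$-Lipschitz on the support of $r$. Hence
\begin{equation}\label{r}
K(\theta_1\omega)[r(\omega,\cdot)]_1\le Cc,\qquad[r(\omega,\cdot)]_m\le C\Lambda(\omega)\rho(\omega)^{-m}\quad(m\le k+1).
\end{equation}
The last bound is tempered.

For the random objects $r,K,\Lambda,\rho,\delta,P^\pm$, a subscript $j$ denotes evaluation at $\theta_j\omega$. Put $\Phi_{n,j}=\Phi(n-j,\theta_j\omega)$. Consider the cut-off system
\begin{equation}\label{cut}
x_{n+1}=\Phi_{n+1,n}x_n+r_n(x_n).
\end{equation}
It agrees with $\varphi$ as long as $|x_n|\le\rho_n$.

For $\nu\in\mathcal I$, let $Y_\nu$ be the space of sequences $(x_n)_{n\ge0}$ with finite norm $\|x\|_\nu=\sup_ne^{-\nu n}|x_n|$. Define
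\[
(\mathcal Gy)_n=\sum_{0\le j<n}\Phi_{n,j+1}P^-_{j+1}y_j-\sum_{j\ge n}\Phi_{n,j+1}P^+_{j+1}y_j .
\]
Summing geometric series gives
\begin{equation}\label{green}
\|\mathcal Gy\|_\nu\le\Big(\frac1{e^\nu-e^\beta}+\frac1{e^\alpha-e^\nu}\Big)\sup_jK_{j+1}e^{-\nu j}|y_j| .
\end{equation}
A sequence $x\in Y_\nu$ solves \eqref{cut} with $P^-x_0=\xi$ if and only if
\begin{equation}\label{LP}
x_n=\Phi_{n,0}\xi+\big(\mathcal G(r_j(x_j))_j\big)_n .
\end{equation}
This follows from variation of constants, since $|\Phi_{n,N}P_N^+x_N|\le K_Ne^{\alpha(n-N)}|x_N|\to0$ as $N\to\infty$.

By \eqref{r} and \eqref{green}, we can choose $c$ so that the right side of \eqref{LP} is a $\frac12$-contraction on every $Y_\nu$ with $\nu\in\mathcal I$. These spaces are nested, so the fixed point $x(\xi)$ does not depend on $\nu$. It satisfies $x(0)=0$ and
\begin{equation}\label{lip}
\|x(\xi)-x(\xi')\|_\nu\le2K(\omega)|\xi-\xi'| .
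\end{equation}
Set
\[
h^s(\xi,\omega)=P^+x_0(\xi)=-\sum_{j\ge0}\Phi_{0,j+1}P^+_{j+1}r_j(x_j(\xi)).
\]
This map is Lipschitz. As a limit of iterates, $h^s(P^-(\omega)y,\omega)$ is measurable in $(y,\omega)$. Each term of the series is $o(|\xi|)$ and is bounded by $CKe^{(\eta-\alpha)j}|\xi|$, so $h^s(\xi,\omega)=o(|\xi|)$. The graph consists exactly of the initial points of solutions of \eqref{cut} in $Y_\eta$. It is therefore invariant under \eqref{cut}, which gives local invariance.

Now let $\eta<0$. Choose $\eta'\in\mathcal I$ with $\eta'<\eta$, and define the tempered variable
\[
\delta(\omega)=\frac1{2K(\omega)}\inf_{n\ge0}e^{-\eta'n}\rho_n .
\]
If $|\xi|<\delta$, then \eqref{lip} gives $|x_n(\xi)|\le2K\delta e^{\eta'n}\le\rho_n$. So $x(\xi)$ is an orbit of $\varphi$, and $|P_n^-x_n|<\delta_n$ for large $n$, uniformly in $\xi$. For $n\le t\le n+1$ we have $|\varphi(t,\omega,x_0)|\le\Lambda_n|x_n|$. Hence $M^s_{\rm loc}\subset\cW^s$, which gives one inclusion in \eqref{Ws}.

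Conversely, let $x_n$ be the orbit of a point of $\cW^s(\omega)$. By temperedness, $|x_n|\le\rho_n$ and $|P^-_nx_n|<\delta_n$ for all large $n$. A tail of the orbit is then a solution of \eqref{cut} in $Y_\eta$. So $x_n\in M^s_{\rm loc}(\theta_n\omega)$ for large $n$.
\end{proof}

\section{\bf Smoothness of Stable Manifolds}

\begin{theorem}\label{smooth}
If $(k+1)\beta<\alpha$, the maps $h^s(\cdot,\omega)$ in Theorem \ref{stable} can be chosen of class $C^{k,1}$. This condition always holds when $\beta\le0$, and in particular when $\eta<0$.
\end{theorem}

\begin{proof}
Choose $\eta_1>\beta$ and $\gamma\ge0$ with $\gamma>\eta_1$ and $\eta_1+k\gamma<\alpha$. If $\beta<0$, take $\gamma=0$ and $\eta_1$ close to $\beta$. Otherwise take both slightly larger than $\beta$. Put $\eta_m=\eta_1+(m-1)\gamma$. In the preceding proof, let $\mathcal I$ contain $\eta_1,\dots,\eta_{k+1}$. We claim that
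\begin{equation}\label{ind}
\|\Delta_{\xi_1}\cdots\Delta_{\xi_m}x(\xi)\|_{\eta_m}\le C_m(\omega)|\xi_1|\cdots|\xi_m|,\qquad1\le m\le k+1 .
\end{equation}
For $m=1$ this is \eqref{lip}.

Let $m\ge2$, and denote the left side of \eqref{ind} by $d$. It is finite, since $x(\xi)\in Y_{\eta_m}$ for every $\xi$. Apply the $m$ differences to \eqref{LP}; the linear term disappears. Estimate the differences of $r_j(x_j)$ by Lemma \ref{diff}(ii), and use \eqref{green}.

The partition with one block contributes at most $d/2$. For a partition $\pi$ with at least two blocks,
\[
\sum_{B\in\pi}\eta_{|B|}=\eta_m-(|\pi|-1)(\gamma-\eta_1)\le\eta_m-(\gamma-\eta_1).
\]
By the induction hypothesis, it contributes at most
\[
C(\omega)\,\sup_{j\ge0}\Big(K_{j+1}[r_j]_{|\pi|}\,e^{-(\gamma-\eta_1)j}\Big)|\xi_1|\cdots|\xi_m| .
\]
The supremum is finite by \eqref{r} and temperedness. This proves \eqref{ind}. Hence $[h^s(\cdot,\omega)]_m<\infty$ for $m\le k+1$, and Lemma \ref{diff}(i) applies.
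\end{proof}

\section{\bf Smooth Unstable Manifolds}

Let $\cW^u(\omega)$ be the set of points $x(0)$ of backward orbits $(x(t))_{t\le0}$ of $\varphi$ over $\omega$ that satisfy
\[
\limsup_{t\to-\infty}|t|^{-1}\log|x(t)|<-\eta .
\]

\begin{theorem}\label{unstable}
Suppose that $\Phi$ has a tempered dichotomy, and let $\beta<\eta<\alpha$. There are Lipschitz maps $h^u(\cdot,\omega):H^+(\omega)\to H^-(\omega)$, measurable in $\omega$, with $h^u(\xi,\omega)=o(|\xi|)$ at $0$, whose graphs $M^u(\omega)$ are locally invariant as in Theorem \ref{stable}. They can be chosen of class $C^{k,1}$ if $\beta<(k+1)\alpha$, which always holds when $\alpha\ge0$.

If $\eta>0$, there is a tempered $\delta>0$ such that the parts $M^u_{\rm loc}(\omega)$ over $|\xi|<\delta(\omega)$ satisfy
\[
\cW^u(\omega)=\bigcup_{n\ge0}\varphi\big(n,\theta_{-n}\omega,M^u_{\rm loc}(\theta_{-n}\omega)\big).
\]
\end{theorem}

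\begin{proof}
Use sequences $(x_n)_{n\le0}$ with the norms $\sup_{n\le0}e^{-\nu n}|x_n|$. Such a sequence solves \eqref{cut} with $P^+x_0=\xi$ if and only if
\[
x_n=\Phi_{n,0}\xi+\sum_{j<n}\Phi_{n,j+1}P^-_{j+1}r_j(x_j)-\sum_{n\le j<0}\Phi_{n,j+1}P^+_{j+1}r_j(x_j).
\]
The bound \eqref{green} is unchanged. So there is a unique fixed point, and it satisfies \eqref{lip}. Put $h^u(\xi,\omega)=P^-x_0(\xi)$. Measurability and tangency follow as before. The graph is invariant under \eqref{cut}, since a backward solution can be prolonged by one step.

For smoothness, choose $\eta_1<\alpha$ and $\gamma\le0$ with $\gamma<\eta_1$ and $\eta_1+k\gamma>\beta$. If $\alpha>0$, take $\gamma=0$ and $\eta_1$ close to $\alpha$. Otherwise take both slightly smaller than $\alpha$. The proof of \eqref{ind} then applies, with the decaying factor $e^{-(\eta_1-\gamma)|j|}$.

If $\eta>0$, choose $\eta'\in\mathcal I$ with $\eta'>\eta$, and put $\delta=(2K)^{-1}\inf_{n\le0}e^{-\eta'n}\rho_n$. For $|\xi|<\delta$ we have $|x_n(\xi)|\le\rho_n$, so $x(\xi)$ is a backward orbit of $\varphi$. Filling in the intermediate times and using $\Lambda_n$, we get $M^u_{\rm loc}\subset\cW^u$. Conversely, a backward orbit as in the definition of $\cW^u$ satisfies $|x(n)|\le\rho_n$ and $|P_n^+x(n)|<\delta_n$ for all sufficiently negative integers $n$. For those $n$, it follows that $x(n)\in M^u_{\rm loc}(\theta_n\omega)$.
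\end{proof}

\section{\bf Optimality of the Results}

Linear equations without a flow are well known; see \cite[Section 9.1.2]{DZ} and \cite{GP}. We need a version that applies to every pair $(S,R)$.

\begin{theorem}\label{nec}
Suppose that $\int_0^1\|RS(t)\|_2^2\,dt=\infty$. Take $U=E$, $F=0$, $\sigma=0$ and $g(v)=\langle v,\cdot\rangle e$, where $e\in H$ is a unit vector. Then the solutions of \eqref{spde} have no version that is continuous in $(t,x)$.
\end{theorem}

\begin{proof}
Such a version $u(t,x)$ would almost surely be linear in $x$. Choose $y\in D(A^*)$ with $\langle e,y\rangle=1$. The weak form of the equation gives
\[
\ell(x):=\int_0^1\langle Ru(t,x),dW\rangle=\langle u(1,x)-x,y\rangle-\int_0^1\langle u(t,x),A^*y\rangle\,dt .
\]
So $\ell$ would be a continuous linear functional. For an orthonormal basis $(e_n)$, we would have $\sum_n\ell(e_n)^2<\infty$ almost surely.

Put $a(x)=\int_0^1|RS(t)x|^2dt$ and $X(t)=\int_0^t|Ru(s,x)|^2ds$. The Burkholder inequality gives
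\[
\|u(t,x)-S(t)x\|^2_{L^{2p}(\Omega)}\le C\|X(t)\|_{L^p(\Omega)},\qquad p=1,2 .
\]
For $p=1$ this yields $a(x)\le C\,\E X(1)=C\,\E\ell(x)^2$. For $p=2$, Gronwall's lemma yields $\|X(1)\|_{L^2(\Omega)}\le Ca(x)$, and hence $\|\ell(x)^2\|_{L^2(\Omega)}\le Ca(x)$.

Thus $\Sigma_N=\sum_{n\le N}\ell(e_n)^2$ satisfies $\|\Sigma_N\|_{L^2(\Omega)}\le C\,\E\Sigma_N$. Also $\E\Sigma_N\to\infty$, because $\sum_na(e_n)=\infty$. By the Paley--Zygmund inequality, $\Sigma_N\to\infty$ with positive probability. This is a contradiction.
\end{proof}

\begin{corollary}
Let $R=I$, let $U$ be infinite dimensional, and suppose that $\|S(t)\|\le e^{ct}$. Every equation \eqref{spde} satisfying {\rm(A1)} generates a continuous random dynamical system if and only if
\[
\int_0^1\|S(t)\|_2^2\,dt<\infty .
\]
In that case, if $k\ge1$, Theorems \ref{stable}, \ref{smooth} and \ref{unstable} apply to every stationary solution and every $\eta$ that is not a Lyapunov exponent.
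\end{corollary}

\begin{proof}
Combine Lemma \ref{A2}(ii) with Theorems \ref{rds} and \ref{nec}; in the latter, $E$ may be identified with a subspace of $U$. The integral condition makes $S(t)$ compact for $t>0$, so Lemma \ref{dich}(i) applies.
\end{proof}

For self-adjoint $A$, the condition says that $A$ has compact resolvent and that its eigenvalues satisfy $\sum_n(1+|\lambda_n|)^{-1}<\infty$. For $A=-(-\Delta)^a$ on a bounded domain of $\R^d$, it holds exactly when $2a>d$.

Finally, we show that the global graphs of \cite{DLS2} do not survive nonlinear noise.

\begin{example}\label{ex}
Let $H=U=E=\R^2$, $R=I$, $A={\rm diag}(1,-1)$, $F=0$, $\sigma=0$, $u^*=0$ and $\eta=1/2$. Let $g(u)=\varepsilon\chi(|u|^2)I$, where $\varepsilon>0$ and $\chi$ is smooth, zero on $[0,1]$, positive on $(1,\infty)$ and constant on $[2,\infty)$. The gap condition of \cite{DLS2} holds trivially, and the Lipschitz constant of $g$ is as small as we like.

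In the unit disc the flow is linear. So $\cW^u(\omega)$ contains the segment $[0,\frac12]\times\{0\}$, and no nonzero orbit reaches $0$. The solution from $(\frac12,0)$ enters $\{|u|>1\}$ before time $1$. On this connected set the diffusion is nondegenerate. Hence, with positive probability, the solution lies in the open left half plane at time $2$.

On this event, the image of the segment under $\phi(2,\omega,\cdot)$ is a curve in $\cW^u(\theta_2\omega)$. It leaves $0$ to the right, never returns to $0$, and ends on the left. So it meets the vertical axis at a nonzero point. Thus, with positive probability, $\cW^u$ is not a graph over $H^+=\R\times\{0\}$.
\end{example}

\end{document}
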